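\documentclass[10pt]{article}

\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}

\newcommand{\z}{\mathbb Z}
\newcommand{\q}{\mathbb Q}
\newcommand{\co}{\mathbb C}
\newcommand{\ba}{\mathbb A}
\newcommand{\bh}{\mathbb H}
\newcommand{\cl}{\mathcal L}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\al}{\alpha}
\newcommand{\del}{\delta}
\newcommand{\eps}{\epsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\hf}{\mathrm{HF}}
\newcommand{\cf}{\mathrm{CF}}
\newcommand{\hfh}{\widehat{\mathrm{HF}}}
\newcommand{\chr}{\mathrm{Char}}
\newcommand{\sym}{\mathrm{Sym}}
\newcommand{\im}{\mathrm{im}}
\newcommand{\ev}{\mathrm{even}}
\newcommand{\od}{\mathrm{odd}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\cpb}{\overline{\mathbb{CP}}{}^2}
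\newcommand{\proof}{{\em Proof.}\ }
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}

\title{Theta functions and the instanton $h$-invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The subject of this paper is the homomorphism
\[h:\theta^H_3\to\z\]
which Fr\o yshov \cite{Fr1} extracted from the instanton Floer cohomology of
homology $3$-spheres. He showed that $h(Y)\ge0$ whenever $Y$ bounds a negative
definite $4$-manifold, and that $h(Y)>0$ if in addition the intersection form is
not diagonal. We will replace this by a quantitative bound, and show that the
bound is attained for every Seifert fibred homology sphere.

Let $\cl$ be a definite unimodular lattice of rank $r$. A vector $K\in\cl$ is
{\em characteristic} if $K\cdot a\equiv a\cdot a\bmod2$ for all $a\in\cl$. Set
\[\rho(\cl)=\frac18\Bigl(r-\min_K|K\cdot K|\Bigr),\]
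the minimum being taken over the characteristic vectors. This is an integer.

\begin{thm}\label{main}
Let $X$ be a smooth, compact, oriented $4$-manifold whose boundary is an integral
homology sphere $Y$ and whose intersection form $\cl$ is negative definite. Then
\[h(Y)\ge\rho(\cl).\]
In particular, $b_2(X)\le8h(Y)$ if $\cl$ is even.
\end{thm}

Nothing is assumed about $\pi_1(X)$ or $H_1(X)$. By a theorem of Elkies \cite{El},
$\rho(\cl)\ge0$ with equality only for diagonal $\cl$, so Theorem~\ref{main}
contains the result of \cite{Fr1} just quoted.

The best previous lower bound for $h$ that we know of is Fr\o yshov's inequality
$h(Y)\ge e(\cl)$ from \cite{Fr2}; see Scaduto \cite{Sc2} for extensions and for
variants with other coefficients. The number $e(\cl)$ records the lowest stratum
of reducible instantons, and we recall its definition in Section~\ref{theta}.
There we show that $e(\cl)\le\rho(\cl)$ for every $\cl$. The difference can be
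arbitrarily large: for the sum of $k$ copies of the Leech lattice one has
$e\le2k$ and $\rho=3k$.

Inequalities of the shape of Theorem~\ref{main} are known in Seiberg-Witten theory
\cite{Fr3} and for half the Heegaard Floer correction term $d$ \cite{OS1}. In those
theories $\rho$ comes from the index of a Dirac operator or from a grading formula,
neither of which is available for instantons. Our second theorem compares $h$ with
$d$ directly. The almost rational plumbings of N\'emethi \cite{Ne} are recalled in
Section~\ref{plumb}.

\begin{thm}\label{ar}
If the homology sphere $Y$ is the boundary of a negative definite, almost rational
plumbing with intersection form $\cl$ then
\[h(Y)=\rho(\cl)=d(Y)/2.\]
In particular, $h=d/2$ on the subgroup of $\theta^H_3$ generated by the Seifert
fibred homology spheres.
\end{thm}

For example, let $a,b\ge2$ be coprime. From the known value of $d$ (see \cite{BN})
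we obtain
\[h(\Si(a,b,ab-1))=\#\{(i,j)\in\z_{\ge0}^2\;:\;ia+jb<(a-1)(b-1)/2\}.\]
The case $a=2$ was found in \cite{Fr2}, where it is pointed out that the upper and
lower bounds of that paper do not meet in general. We do not know whether $h=d/2$
for all homology spheres.

The proof of Theorem~\ref{main} runs as follows. Taking the connected sum with a
$3$-manifold which carries a non-trivial admissible bundle removes all reducibles.
In that setting we show that, up to a bounded power of $u-8$, the relative Donaldson
invariants of $X$ satisfy all linear relations which hold between the Taylor
coefficients of a theta function of $\cl$. These coefficients are rational functions
of $u$, and their poles at $u=\pm8$ are governed by the characteristic vectors. It
follows that a certain polynomial of degree $2\rho(\cl)$ divides a non-zero
polynomial of degree $2h(Y)$. No analysis of the higher strata of reducibles is
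needed.

Several of the ideas come from earlier work. The theta functions are modelled on
those in G\"ottsche's wall-crossing formula \cite{Go}, which was derived from the
blow-up formula of Fintushel and Stern \cite{FS3} under the assumption of the
Kotschick-Morgan conjecture. Their expansion at a second cusp is exploited by
G\"ottsche and Zagier \cite{GZ}, and is also the mechanism of \cite{El}. Relations
coming from embedded spheres in closed $4$-manifolds are due to Fintushel and Stern
\cite{FS2} and Wieczorek \cite{Wi}. For framed instanton homology, where $u-8$ acts
as zero, the decomposition in Section~\ref{spheres} is due to Baldwin and Sivek
\cite{BS}, while the sphere relations and the comparison with lattice homology are due
to Alfieri, Baldwin, Dai and Sivek \cite{ABDS}. We need these statements to all orders
in $u-8$. The induction over graphs in Section~\ref{plumb} follows the pattern of
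\cite{OS2}, \cite{Ne}, \cite{ABDS}, and stabilization by $E_8$ plumbings is used in
\cite{Fr1}, \cite{Fr2}.

\section{Preliminaries}\label{prelim}

Here we collect the results from gauge theory on which the paper rests. Manifolds are
smooth, compact, oriented and connected, and Floer groups have complex coefficients.
A {\em bundle} is a $\mathrm U(2)$ bundle, and gauge transformations have
determinant~$1$. On a negative definite lattice we write $\la a,b\ra=-a\cdot b$ and
$|a|^2=\la a,a\ra$, extended complex bilinearly. For a $4$-manifold $W$ set
$\ba(W)=\co[x]\otimes\sym(H_2(W;\co))$, where $x$ is the point class, and for a
lattice set $\ba(\cl)=\co[x]\otimes\sym(\cl\otimes\co)$.

\subsection{Homology spheres}\label{homsph}

The following facts are in \cite[Sections 3, 6 and 8]{Fr1}. The invariant $h$ is
additive, it is non-negative on boundaries of negative definite manifolds, and
$h(S)=1$ for $S=\Si(2,3,5)$. If $\lambda$ is Casson's invariant, with
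$\lambda(S)=-1$, and $\hfh(Y)$ is the reduced instanton Floer group, then
\begin{equation}\label{casson}
h(Y)=-\lambda(Y)-\tfrac12\chi(\hfh(Y)).
\end{equation}
Suppose $h=h(Y)>0$. Then there are linear forms $\del_0,\del_1,\dots$ on $\hf(Y)$,
supported in degrees divisible by $4$, and a map $u:\ker\del_0\to\hf(Y)$ of
degree~$4$, such that $\del_{j+1}=\del_ju$ on $\ker\del_0$. The forms
$\del_0,\dots,\del_{2h-1}$ are a basis for the span of all the $\del_j$. Their common
kernel is $\hfh(Y)$. It is preserved by $u$, and $u^2-64$ is nilpotent on it.

Now let $X$ be negative definite, with $b_1(X)=0$ and with any homology sphere $Y$ as
boundary. For $k\ge1$ let $X^{(k)}$ be the boundary sum of $X$ with $k$ copies of the
$-E_8$ plumbing. Its boundary is $Y^{(k)}=Y\#kS$, and
\[h(Y^{(k)})=h(Y)+k>0.\]
We always give $X^{(k)}$ the bundle which is trivial over $X$ and whose first Chern
class has square $-4$ on each plumbing. A vector of norm $4$ in $E_8$ is shortest in
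its class mod~$2$, so reducible instantons over $X^{(k)}$ have index at least $8k-3$.
The relative Donaldson invariant
\[\Psi(z)\in\hf^\ev(Y^{(k)})\]
is therefore defined for $z\in\sym(H_2(X;\co))$ of degree $\le4k-4$. The reducibles of
index $8k-3$ all count with the same sign, and the main proposition of
\cite[Section~4]{Fr1} gives
\begin{equation}\label{lowest}
\del_j\Psi(1)=0\quad\text{for $j<2k-1$},\qquad\del_{2k-1}\Psi(1)\neq0.
\end{equation}

\subsection{Non-trivial admissible bundles}\label{adm}

By a {\em test manifold} we mean a closed $3$-manifold $Z$ with a bundle which has odd
degree on some surface. Let $Y$ be any closed $3$-manifold with a bundle. Then $Z\#Y$
carries no reducible projectively flat connections, $u$ is an endomorphism of
$\hf(Z\#Y)$, and $u^2-64$ is nilpotent \cite[Section~6]{Fr1}. Define
\[F(Y)=\text{the generalized $8$-eigenspace of $u$ on $\hf(Z\#Y)$},\qquad V=F(S^3).\]
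These depend on $Z$. Since $u$ has degree $4$ it anticommutes with the involution
$\iota$ which is $+1$ in four consecutive degrees mod~$8$ and $-1$ in the others. Hence
$\hf(Z\#Y)=F(Y)\oplus\iota F(Y)$. The same remark applies to $\hfh$.

Let $W$ be a cobordism from $Y_0$ to $Y_1$ with a bundle, whose first Chern class we
denote by $w$. The sum of $W$ and $[0,1]\times Z$ along an arc defines maps
\[D_W(z):\hf(Z\#Y_0)\to\hf(Z\#Y_1),\qquad z\in\ba(W),\]
with $4D_W(xz)=uD_W(z)=D_W(z)u$. Unless the contrary is stated we restrict these to
maps $F(Y_0)\to F(Y_1)$. A $4$-manifold with connected boundary is regarded as a
cobordism from $S^3$ by removing a ball. Each $D_W$ is defined up to an overall sign,
and we suppress such signs in identities between different cobordisms. We need three
properties.

\begin{description}
\item[(i)]{\em Composition.} $D_{W\cup W'}(zz')=D_{W'}(z')D_W(z)$.

\item[(ii)]{\em Blow-up formula} (\cite{FS3}; for cobordism maps see
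\cite[Section~5.1]{BS}). Let $e$ be the exceptional class of $W\#\cpb$, and let
$\eps\in\{0,1\}$ be the parity of $w(e)$. Then for $z\in\ba(W)$,
\[D_{W\#\cpb}(\exp(te)z)=D_W(B_\eps(t)z),\]
where $B_0=\exp(-xt^2/6)\sigma_3(t)$ and $B_1=\exp(-xt^2/6)\sigma(t)$. These are the
Weierstrass functions of the cubic whose roots $\xi_i$ satisfy $\xi_1+\xi_2+\xi_3=0$,
$\xi_3=-x/3$ and $(\xi_1-\xi_3)(\xi_2-\xi_3)=1$. Both series lie in $\q[x][[t]]$, and
$B_0=1+O(t^4)$, $B_1=t+O(t^3)$.

\item[(iii)]{\em Floer's exact triangle} (\cite{BD}, \cite[Section~5]{Fr1},
\cite{Sc1}). A $2$-handle cobordism $W_1$ belongs to a $3$-periodic sequence of such
cobordisms $W_j$, in which each handle is attached along a $(-1)$-framed meridian of
the preceding attaching circle. Each $W_j\cup W_{j+1}$ thus contains a sphere of square
$-1$. Any bundle over $W_1$ extends over the sequence so that $w$ is odd on all these
spheres. For such an extension the associated $\mathrm{SO}(3)$ bundles are
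$3$-periodic, the maps $D_{W_j}(1)$ form a long exact sequence, and the degrees of
three consecutive maps have odd sum.
\end{description}

\begin{lemma}\label{test}
For every $n$ there is a test manifold $Z$ such that $\hf(Z)$ is supported in degrees
of one parity and $(u-8)^nV\neq0$.
\end{lemma}

\proof Let $Y$ and $Z$ be the results of $-1$ and $0$ surgery on the negative
$(2,2m-1)$ torus knot, and give $Z$ the non-trivial bundle. Then
$Y=\Si(2,2m-1,4m-3)$, so $\hf(Y)$ lies in even degrees \cite{FS1} and
$h=h(Y)=\lfloor m/2\rfloor$ \cite[Section~2]{Fr2}. As $\hf(S^3)=0$, the exact triangle
gives an isomorphism $\hf(Y)\to\hf(Z)$, and this commutes with $u$ on $\ker\del_0$
(see \cite[Sections 3 and 6]{Fr1}). Choose $\al_0\in\hf^\ev(Y)$ with
\begin{equation}\label{alzero}
\del_j\al_0=0\quad\text{for $j<2h-1$},\qquad\del_{2h-1}\al_0\neq0.
\end{equation}
The classes $u^j\al_0$, $0\le j<2h$, are defined and linearly independent. So the
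minimal polynomial of $u$ on $\hf(Z)$ has degree at least $2h$. By nilpotency and the
symmetry $\iota$ it is a power of $u^2-64$. It suffices to take $h>n$.\qed

\subsection{Connected sums}

Let $Y$ be a homology sphere. The standard cobordism from $Z\sqcup Y$ to $Z\#Y$ induces
a map
\[\Pi:\hf(Z)\otimes\hf(Y)\to\hf(Z\#Y),\qquad u\Pi(y\otimes\al)=\Pi(uy\otimes\al).\]
In the situation of Subsection~\ref{homsph} the usual gluing formula gives
\begin{equation}\label{glue}
D_{X^{(k)}}(z)y=\Pi(y\otimes\Psi(z))\qquad\text{if $\deg z\le4k-4$.}
\end{equation}
Indeed, the moduli spaces involved have dimension at most $8k-8$. When the neck along
$Y^{(k)}$ is stretched no reducible can therefore appear over $X^{(k)}$, and
factorization through the trivial connection, which costs three dimensions, is excluded
by counting.

We also use Fukaya's connected sum theorem \cite{Fu}, in the form given in
\cite[Section~7.4]{Do} and, for one non-trivial bundle, in \cite[Theorem~9.3]{Sc1}; see
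also \cite[Section~5.2]{Lim}. Let $A=\cf(Z)$ and $C=\cf(Y)$, and let $v,\del,\del'$ be
the cochain level operations of \cite{Fr1} (for the equivalent description of $v$ by
holonomy see \cite[Section~7.3]{Do}). Form the complex
\[(A\otimes C)\oplus A\oplus(A\otimes C)',\]
where the last summand is a copy of the first with degrees shifted by $3$. The
differential consists of those of the summands together with
\[y\mapsto y\otimes\del',\qquad
(y\otimes\al)'\mapsto(vy\otimes\al-y\otimes v\al)+\del(\al)y.\]
Here we omit signs and non-zero normalizing constants, which have no effect on what
follows. The theorem provides a quasi-isomorphism from this complex to $\cf(Z\#Y)$ whose
restriction to the first summand induces $\Pi$.

\begin{prop}\label{sum}
Suppose $h=h(Y)>0$, and set $M=\co[u]\oplus\hfh(Y)$. There is a linear map
$(\pi,\pi'):\hf(Y)\to M$ with the following properties, for every test manifold $Z$.
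\begin{description}
\item[(i)]The rule $\Pi(y\otimes\al)\mapsto y\otimes(\pi\al,\pi'\al)$ defines an
isomorphism of $\co[u]$ modules $\im\,\Pi\to\hf(Z)\otimes_{\co[u]}M$.
\item[(ii)]Grade $\hf(Z\#Y)$ mod~$2$ so that $\Pi$ is even. Then there is a linear
isomorphism of odd degree from $\mathrm{coker}\,\Pi$ to
$\mathrm{Tor}_1^{\co[u]}(\hf(Z),\hfh(Y))$.
\item[(iii)]If $\del_j\al=0$ for $j<n$ and $\del_n\al\neq0$ then $\pi\al$ is a non-zero
polynomial of degree $2h-1-n$.
\end{description}
\end{prop}

\proof The summand $A\otimes C$ is a subcomplex, and the quotient is the cone of
$1\otimes\del$. Since $\del_0$ is onto, the cohomology of the quotient is
$\hf(Z)\otimes\ker\del_0$. Thus $\Pi$ lies in an exact triangle with the map
\begin{equation}\label{conn}
u\otimes1-1\otimes u:\hf(Z)\otimes\ker\del_0\to\hf(Z)\otimes\hf(Y).
\end{equation}
Choose $\al_0$ as in (\ref{alzero}). The classes $u^j\al_0$, $j<2h$, form a basis for a
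complement of $\hfh(Y)$ in $\hf(Y)$, and those with $j<2h-1$ do the same in
$\ker\del_0$. Let $(\pi,\pi')$ send $u^j\al_0$ to $u^j\in\co[u]$ and be the identity on
$\hfh(Y)$. We obtain a free resolution
\[0\to\co[u]\otimes\ker\del_0\xrightarrow{u\otimes1-1\otimes u}
\co[u]\otimes\hf(Y)\to M\to0.\]
Tensoring its first map with $\hf(Z)$ gives (\ref{conn}), whence (i) and (ii). Part
(iii) holds because $\del_nu^j\al_0=\del_{n+j}\al_0$.\qed

\section{Theta functions}\label{theta}

This section contains no gauge theory. For $\tau$ in the upper half plane set
$q=\exp(\pi i\tau)$, and let
\[\theta_2=\sum_nq^{(n+1/2)^2},\qquad\theta_3=\sum_nq^{n^2},\qquad
\theta_4=\sum_n(-1)^nq^{n^2}\]
be the usual theta constants, which have no zeros. We regard $x$ as the function
\[x=\frac{\theta_2^4+\theta_3^4}{(\theta_2\theta_3)^2},\qquad\text{so that}\qquad
x^2-4=\frac{\theta_4^8}{(\theta_2\theta_3)^4}.\]

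\begin{defn}
Let $\cl$ be a negative definite unimodular lattice of rank $r$, and $w\in\cl$. Define a
$\co[x]$-linear map $\Theta_w$ from $\ba(\cl)$ to holomorphic functions of $\tau$ by
\begin{equation}\label{thinf}
\Theta_w(\exp a)=\frac{\exp(\gamma_0|a|^2)}{\theta_4^r}\sum_{y\in\cl}(-1)^{|y|^2}
q^{|y+w/2|^2}\exp\Bigl(\frac{i\la2y+w,a\ra}{\theta_2\theta_3}\Bigr),
\end{equation}
where $a\in\cl\otimes\co$ and
$\gamma_0=2\theta_4^{-1}(\theta_2\theta_3)^{-2}\sum_n(-1)^nn^2q^{n^2}$.
\end{defn}

For the lattice $\z e$ with $|e|^2=1$ one has
\begin{equation}\label{rankone}
\Theta_0(\exp te)=B_0(t),\qquad\Theta_e(\exp te)=iB_1(t).
\end{equation}
To see this, take the period lattice $\pi\theta_2\theta_3(\z+\tau\z)$ and use the
classical formulas of \cite[Chapter~21]{WW}. They give
$\xi_1-\xi_3=\theta_3^2/\theta_2^2$ and $\xi_2-\xi_3=\theta_2^2/\theta_3^2$, so the
cubic is the one in the blow-up formula. They also express $\sigma_3(t)$ and $\sigma(t)$
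as one and the same Gaussian times $\theta_4(t/\theta_2\theta_3)/\theta_4$ and
$\theta_1(t/\theta_2\theta_3)/\theta_4$, respectively, where $\theta_j(\cdot)$ are
Jacobi's theta functions. The Gaussian in $B_0$ is fixed by the absence of a term in
$t^2$, and this is how $\gamma_0$ was chosen.

We next expand at the cusp $\tau=0$. Set $\tau'=-1/\tau$ and
\[p=\exp(2\pi i\tau'),\qquad\La=\co[[p]],\qquad
\omega=\theta_3(\tau')\theta_4(\tau'),\qquad
\vartheta=\sum_{k\ \mathrm{odd}}p^{(k^2-1)/8}.\]
Both $\omega=1-4p+\cdots$ and $\vartheta=2+2p+\cdots$ are units of $\La$. Jacobi's
transformation formulas give
\[\theta_2\theta_3=-i\tau'\omega,\qquad\theta_4=(-i\tau')^{1/2}p^{1/8}\vartheta,\qquad
x=2+64p+\cdots\in\La.\]
In particular $\La=\co[[x-2]]$. Write $(-1)^{|y|^2}=\exp(\pi i\la c,y\ra)$ with $c$
characteristic. Poisson summation then turns the sum in (\ref{thinf}) into
\[(-i\tau')^{r/2}\sum_Ki^{\la w,K\ra}
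\exp\Bigl(\pi i\tau'\Bigl|\frac K2-\frac a{\pi\theta_2\theta_3}\Bigr|^2\Bigr),\]
where $K$ runs through the characteristic vectors. Therefore
\begin{equation}\label{thzero}
\Theta_w(\exp a)=\frac{\exp(\gamma|a|^2)}{\vartheta^r}
\sum_Ki^{\la w,K\ra}p^{(|K|^2-r)/8}\exp(\la K,a\ra/\omega)
\end{equation}
for a function $\gamma$ which is independent of $\cl$ and $w$. Since $B_0$ has no term
in $t^2$, we have $\gamma=-(2\omega^2\vartheta)^{-1}\sum_{k\ \mathrm{odd}}k^2p^{(k^2-1)/8}$,
which lies in $\La$.

\begin{prop}\label{image}
Let $\rho=\rho(\cl)$.
\begin{description}
\item[(i)]The image of $\Theta_w$ is $(x^2-4)^{-\rho}\,\co[x]$.
\item[(ii)]$\Theta_0(1)=(x^2-4)^{-\rho}P(x)$ for a monic polynomial $P$ of degree
$2\rho$.
\end{description}
\end{prop}

\proof The substitutions $\tau\mapsto\tau+2$ and $\tau'\mapsto\tau'+1$ generate the
modular group $\Ga^0(2)$. It has two cusps, with local parameters $q$ and $p$. The
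function $x$ changes sign under the first substitution and is invariant under the
second. So $x^2-4$ is a modular function whose only pole is a simple one at $q=0$, and
whose only zero is at $p=0$. It follows that $x$ takes every value except $\pm2$, and
that the modular functions with no poles in the upper half plane form the ring
$\co[x^2,(x^2-4)^{-1}]$.

Let $f=\Theta_w(a^m)$. Replacing $y$ by $-y-w$ in (\ref{thinf}) shows that $f=0$ unless
$m\equiv|w|^2\bmod2$. Under $\tau\mapsto\tau+2$ the constant $\theta_2$ is multiplied by
$i$, so $f$ is multiplied by $i^{|w|^2-m}=\pm1$. Since $|K|^2\equiv r\bmod8$, formula
(\ref{thzero}) shows that $f$ is invariant under $\tau'\mapsto\tau'+1$. The two formulas
also show that $f$ is meromorphic at the cusps. Hence $f$ or $xf$ lies in
$\co[x^2,(x^2-4)^{-1}]$, and in the second case $xf$ vanishes at $x=0$. Thus $f$ is an
even or odd element of $\co[x,(x^2-4)^{-1}]$.

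By (\ref{thzero}) the pole of $f$ at $x=2$ has order at most $\rho$. The order is exactly
$\rho$ for some $a$ and $m$, because the functions $\exp\la K,a\ra$ with $|K|^2$ minimal
are linearly independent. By parity the same holds at $x=-2$. So
$(x^2-4)^\rho\,\im\,\Theta_w$ is an ideal in $\co[x]$ which vanishes at neither of
$\pm2$. It has no other zero either, because for fixed $\tau$ the sum in (\ref{thinf}) is
a non-zero Fourier series. This proves (i).

As $q\to0$ we have $x\to\infty$ and $\Theta_0(1)\to1$, which gives (ii).\qed

We can now compare $\rho$ with the invariant of \cite{Fr2}. By definition, $e(\cl)$ is
the largest value of $\lceil(|w|^2-m)/4\rceil$, where $w$ is shortest in $w+2\cl$, where
$m\ge0$ has the parity of $|w|^2$, and where for some $a\in\cl$ the number
\[\eta=\sum_{y\in\cl,\;|2y+w|^2=|w|^2}(-1)^{|y|^2}\la2y+w,a\ra^m\]
is non-zero.

\begin{cor}
$e(\cl)\le\rho(\cl)$.
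\end{cor}

\proof As $q\to0$ we have $\theta_2\theta_3\sim2q^{1/4}$, $4x\sim q^{-1/2}$ and
$\gamma_0\to0$. If $\eta\neq0$ then $\Theta_w(a^m)\sim(i/2)^m\eta\,q^{(|w|^2-m)/4}$, so
this rational function of $x$ has degree $-(|w|^2-m)/2$. By the proposition its degree is
at least $-2\rho$.\qed

In the Leech lattice every class mod~$2$ contains a vector of norm at most $8$
\cite{CS}. For the sum of $k$ copies this gives $e\le2k$, whereas $\rho=24k/8=3k$.

\section{Embedded spheres}\label{spheres}

Fix a test manifold $Z$. On each $F(Y)$ the operator $x-2=(u-8)/4$ is nilpotent, so
$F(Y)$ is a $\La$ module on which $p$ is nilpotent, and all cobordism maps are
$\La$-linear. For a cobordism $W$ with a bundle we introduce the formal power series
\[G_W(a)=\exp(\gamma\omega^2\,a\cdot a)\,D_W(\exp(\omega a)),\qquad a\in H_2(W;\co).\]
The composition law reads $G_{W\cup W'}(a+a')=G_{W'}(a')G_W(a)$. By (\ref{rankone}) and
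(\ref{thzero}) the blow-up formula becomes
\begin{equation}\label{blow}
\begin{gathered}
G_{W\#\cpb}(a+te)=g_\eps(t)\,G_W(a),\\
g_\eps(t)=\vartheta^{-1}\sum_{k\ \mathrm{odd}}(-1)^{\eps(k-1)/2}p^{(k^2-1)/8}\exp(kt).
\end{gathered}
\end{equation}
Modulo $p$ we have $g_0=\cosh$ and $g_1=\sinh$.

For a negative definite lattice $\cl$, unimodular or not, let $\chr(\cl)$ be the set of
$K\in\cl\otimes\q$ with $\la K,a\ra\equiv|a|^2\bmod2$ for all $a\in\cl$. For $s\in\cl$
set
\[\nu(K,s)=\tfrac12(\la K,s\ra+|s|^2)=\tfrac18(|K+2s|^2-|K|^2).\]

\begin{prop}\label{structure}
Let $X$ be a $4$-manifold with connected boundary $Y$ and with a bundle. Let
$\cl\subset H_2(X;\z)$ be a negative definite lattice with a basis $s_1,\dots,s_r$ of
classes of embedded spheres. Then there are unique $\La$-linear maps $G_K:V\to F(Y)$,
$K\in\chr(\cl)$, almost all zero, such that
\[G_X(a)=\sum_K\exp\la K,a\ra\,G_K\qquad\text{for $a\in\cl\otimes\co$.}\]
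If $s=\pm s_i$ and $\nu=\nu(K,s)\ge0$ then
\begin{equation}\label{adj}
G_{K+2s}=(-1)^{w(s)}p^\nu G_K.
\end{equation}
\end{prop}

The spheres may intersect each other. We first prove a lemma about lens spaces. Let $N_n$
be the disc bundle over $S^2$ of Euler number $-n$, where $n\ge1$, and let $L_n$ be its
boundary. For $n\ge2$ a handle along a $(-1)$-framed meridian gives a cobordism $U_n$ from
$L_n$ to $L_{n-1}$, with $N_n\cup U_n=N_{n-1}\#\cpb$. Let $C_n=U_n\cup\dots\cup U_2$, a
cobordism from $L_n$ to $S^3$, and let $C_1$ be the product. Then $N_n\cup C_n$ is a ball
blown up $n$ times. The zero section of $N_n$ has class $e_1+\dots+e_n$, and $H_2(C_n;\co)$
consists of the classes $b=\sum b_ie_i$ with $\sum b_i=0$.

\begin{lemma}\label{lens}
Fix a bundle over $L_n$ and let $\xi\in F(L_n)$. If the series $G_{C_n}(b)\xi$ vanishes
for every extension of the bundle over $C_n$ then $\xi=0$.
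\end{lemma}

\proof For $n=1$ there is nothing to prove. Let $n\ge2$, and extend the bundle over
$N_n\cup U_n$ so that it is odd on the exceptional sphere. By the composition law and
induction, $D_{U_n}(1)\xi=0$. The exact triangle gives $\xi=D_{N_n}(1)y$ for some
$y\in V$. Extending the bundle further over $C_{n-1}$ we find from (\ref{blow}) that
\[0=G_{C_n}(b)\xi=\prod_ig_{\eps_i}(b_i)\,y,\]
where $\eps_i$ is the parity of $w(e_i)$. Modulo $p$ each factor is $\cosh b_i$ or
$\sinh b_i$, and since $n\ge2$ none of these vanishes identically on the hyperplane
$\sum b_i=0$. Some coefficient of the product is therefore a unit of $\La$, so
$y=0$.\qed

{\em Proof of Proposition~\ref{structure}.} Let $s=\pm s_i$ and $n=|s|^2$, and identify a
neighbourhood of the sphere with $N=N_n$. For any extension of the bundle over $C_n$ we
have
\[G_{C_n}(b)G_N(ts)=\prod_{l=1}^ng_{\eps_l}(t+b_l)=\sum_j\exp(jt)R_j(b),\]
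where $j\equiv n\bmod2$ and
\[R_j(b)=\vartheta^{-n}\sum_{\substack{k_l\ \mathrm{odd}\\ \sum k_l=j}}\ \prod_l
(-1)^{\eps_l(k_l-1)/2}p^{(k_l^2-1)/8}\exp(k_lb_l).\]
Adding $2$ to every $k_l$ leaves $\sum k_lb_l$ unchanged, and
$\sum\eps_l\equiv w(s)\bmod2$. Hence
\[R_{j+2n}=(-1)^{w(s)}p^{(j+n)/2}R_j.\]
Since $p$ is nilpotent on $V$ there is a $J$, independent of the extension, such that
$R_j$ acts as zero for $|j|>J$. By Lemma~\ref{lens} the series $G_N(ts)$ is annihilated
by $\prod(d/dt-j)$, the product being over $|j|\le J$, $j\equiv n\bmod2$. So it is a
finite sum $\sum_j\exp(jt)G_j$ with $G_{C_n}(b)G_j=R_j(b)$. A second application of the
lemma gives
\begin{equation}\label{adjloc}
G_{j+2n}=(-1)^{w(s)}p^{(j+n)/2}G_j\qquad\text{if $j+n\ge0$.}
\end{equation}

Let $W$ be the closure of $X\setminus N$. Every $a\in\cl\otimes\co$ can be written as
$ts+a'$ with $a'$ orthogonal to $s$. Then $a'$ comes from $W$, and
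\begin{equation}\label{split}
G_X(ts+a')=\sum_j\exp(jt)\,G_W(a')G_j.
\end{equation}
Thus $G_X$ is annihilated by a polynomial in the directional derivative $\partial_{s_i}$
whose roots are simple and are integers congruent to $|s_i|^2$ mod~$2$. This holds for
every $i$, so $G_X$ is a finite sum of exponentials as stated. Comparing with
(\ref{split}) we get
\[\sum_{\la K,s\ra=j}\exp\la K,a'\ra\,G_K=G_W(a')G_j.\]
The vectors $K$ in this sum have distinct restrictions to $s^\perp$, and $K+2s$ has the
same restriction as $K$. So (\ref{adj}) follows from (\ref{adjloc}).\qed

\begin{defn}
In the situation of Proposition~\ref{structure} let $\bh$ be the $\La$ module with
generators $[K]$, $K\in\chr(\cl)$, and relations
\[[K+2s]=(-1)^{w(s)}p^{\nu(K,s)}[K]\qquad\text{for $s=\pm s_i$, $\nu(K,s)\ge0$.}\]
Define $T:\bh\otimes_\La V\to F(Y)$ by $T([K]\otimes y)=G_Ky$.
\end{defn}

The module $\bh$ does not depend on $Z$. The image of $T$ is the span of the images of the
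maps $D_X(z)$, $z\in\ba(\cl)$.

Call $K$ {\em small} if $|\la K,s_i\ra|\le|s_i|^2$ for all $i$. There are finitely many
small vectors. If $K$ is not small then $\la K,s\ra>|s|^2$ for some $s=\pm s_i$, and
$[K]$ is $\pm[K-2s]$ times a positive power of $p$. Repeating this step, which decreases
$|K|^2$, we find for every $K$ a small $K'$ with
\begin{equation}\label{descent}
[K]=\pm p^{(|K|^2-|K'|^2)/8}[K'].
\end{equation}
Hence $\bh$ is finitely generated, and $[K]\to0$ in the $p$-adic topology as
$|K|^2\to\infty$.

\begin{lemma}\label{tower}
Suppose $\cl$ is unimodular and $w$ vanishes on $\cl$. Let $K_0$ be a shortest
characteristic vector, and set $m(K)=(|K|^2-|K_0|^2)/8$. Then there is an $\ell\ge0$ such
that $p^\ell[K]=p^{\ell+m(K)}[K_0]$ for all $K$.
\end{lemma}

\proof The relations now involve no signs, so by (\ref{descent}) we need only consider
small $K$. Since $\chr(\cl)=K_0+2\cl$, each small vector can be joined to $K_0$ by a path
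with steps $\pm2s_i$. Choose such paths, and let $\ell$ be the maximum of $m$ on them. By
the relations, $p^{\ell-m(K)}[K]$ is constant along each path, and so equals
$p^\ell[K_0]$. Multiply by $p^{m(K)}$.\qed

\section{The inequality for $h$}

We now remove the hypothesis that the lattice be generated by spheres. It is essential
that the exponent in the next proposition does not depend on the test manifold.

\begin{prop}\label{relation}
Let $X$ and $\cl$ be as in Theorem~\ref{main}, with $b_1(X)=0$, and give $X$ the trivial
bundle. Then there is an $\ell\ge0$ such that
\[p^\ell D_X(z)=0\]
for every test manifold and every $z\in\ba(X)=\ba(\cl)$ with $\Theta_0(z)=0$.
\end{prop}

We first show how this implies the main theorem.

\medskip
{\em Proof of Theorem~\ref{main} assuming Proposition~\ref{relation}.} Surgery on loops
representing a basis for $H_1(X;\z)/\text{torsion}$ does not change the intersection
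form, so we may assume $b_1(X)=0$. Let $P$ be the polynomial of degree $2\rho$ in
Proposition~\ref{image}. By that proposition there is an element
\[z_1=\sum_ix^ib_i,\qquad b_i\in\sym(\cl\otimes\co),\]
with $\Theta_0(z_1)=(x^2-4)^{-\rho}$. Then $z=1-P(x)z_1$ satisfies $\Theta_0(z)=0$.

Choose $k\ge1$ so that every $b_i$ has degree at most $4k-4$. Apply
Proposition~\ref{sum} to $Y^{(k)}$, and consider the polynomial
\[Q(u)=\pi\Psi(1)-P(u/4)\sum_i(u/4)^i\,\pi\Psi(b_i),\]
which is independent of the test manifold. By Proposition~\ref{relation} and the
composition law, $p^\ell D_{X^{(k)}}(z)y=0$ for all $y\in V$. By (\ref{glue}) the class
$D_{X^{(k)}}(z)y$ lies in $\im\,\Pi$, and its component in the summand
$\hf(Z)\otimes_{\co[u]}\co[u]=\hf(Z)$ is $Q(u)y$. Therefore
\[(u-8)^\ell Q(u)V=0\]
for every test manifold. By Lemma~\ref{test}, $Q$ vanishes to infinite order at $u=8$, so
$Q=0$.

Thus $P(u/4)$ divides $\pi\Psi(1)$. By (\ref{lowest}) and Proposition~\ref{sum}~(iii) the
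latter is a non-zero polynomial of degree
\[2h(Y^{(k)})-1-(2k-1)=2h(Y).\]
Hence $2\rho\le2h(Y)$.\qed

The proof of the proposition requires two lemmas.

\begin{lemma}\label{positive}
If $W$ is a cobordism with a bundle and $b_2^+(W)>0$ then there is an $\ell$ such that
$p^\ell D_W(1)=0$ for every test manifold.
\end{lemma}

\proof Choose a connected surface in $W$ of square $n\ge2$. Blow up $n$ of its points to
obtain $W'$ and a surface $\Si\subset W'$ of square zero. Extend the bundle so that
$w(e_i)=0$ for $i\ge2$, choosing $w(e_1)\in\{0,1\}$ so that $w(\Si)$ is odd. Set $z=1$ if
$w(e_1)=0$, and $z=e_1-e_2$ otherwise. The blow-up formula gives $D_{W'}(z)=D_W(1)$. The
class $e_1-e_2$ is represented by a surface disjoint from $\Si$.

Now cut along $S^1\times\Si$, over which the bundle is admissible. For any polynomial $f$
the map $D_{W'}(f(4x)z)$ depends linearly on $f(u)\psi$, where $\psi\in\hf(S^1\times\Si)$
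is the relative invariant of $D^2\times\Si$. By \cite[Section~6]{Fr1} we have
$(u^2-64)^\ell\psi=0$ for an $\ell$ depending only on the genus of $\Si$. Finally,
$u^2-64$ is $p$ times a unit of $\La$.\qed

\begin{lemma}\label{handle}
Let $\kappa$ be a knot in a rational homology sphere $Y$, and let $W$ be the trace of
surgery on $\kappa$ with a sufficiently negative framing, equipped with any bundle. Then
the other end of $W$ is a rational homology sphere, and there is an $\ell$ such that
$p^\ell\ker D_W(1)=0$ for every test manifold.
\end{lemma}

\proof Choose the framing $m$ so that the traces of both $m$ and $m+1$ surgery are
negative definite. This gives the first assertion. The cobordism preceding $W$ in the
exact triangle is the trace of $m+1$ surgery, turned around and with its orientation
reversed. It has $b_2^+=1$, so the second assertion follows from exactness and
Lemma~\ref{positive}.\qed

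{\em Proof of Proposition~\ref{relation}.} All bundles in this proof are trivial. Choose a
handle decomposition of $X$ with one $0$-handle and no $4$-handles. The projection from
the cellular $2$-cycles onto $\cl=H_2(X;\z)/\text{torsion}$ splits, and the image of a
splitting is a direct summand of the group of $2$-chains. After handle slides we may
assume this image is spanned by a subset of the $2$-handles. Since $b_1(X)=0$, we can
select among the other $2$-handles a subset whose boundaries form a basis for the rational
$1$-chains. Let $X_0\subset X$ consist of the $0$- and $1$-handles and these two sets of
$2$-handles. Then $H_2(X_0;\z)=\cl$ and $b_1(X_0)=0$, so $\partial X_0$ is a rational
homology sphere. By the composition law it suffices to prove the assertion for $D_{X_0}$.

As $X_0$ has no handles of index greater than $2$, the map
$\pi_1(\partial X_0)\to\pi_1(X_0)$ is onto. Take a link in $\partial X_0$ whose components
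represent generators of $\pi_1(X_0)$, and attach $2$-handles along them one at a time,
with framings as in Lemma~\ref{handle}. The result is a simply-connected manifold $X_1$,
and by that lemma it suffices to prove the assertion for $D_{X_1}$ and $z\in\ba(\cl)$.

A basis for $\cl$ is represented in $X_1$ by immersed spheres. Let $X_2=X_1\#n\cpb$ be
obtained by blowing up their self-intersection points. The proper transforms and the
exceptional spheres are embedded, and they form a basis for the unimodular lattice
$\cl'=\cl\oplus\z^n$. Apply Proposition~\ref{structure} and Lemma~\ref{tower} to $\cl'$,
and restrict to $a\in\cl\otimes\co$. The sum over the characteristic vectors of $\z^n$
contributes a factor $\vartheta^n$, so
\[p^\ell G_{X_2}(a)=p^\ell\vartheta^n\sum_{K\in\chr(\cl)}
p^{\rho+(|K|^2-r)/8}\exp\la K,a\ra\,G_{K_0},\]
where $K_0$ is a shortest characteristic vector of $\cl'$ and $\ell$ is independent of the
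test manifold. On $\ba(\cl)$ we have $D_{X_2}=D_{X_1}$ by the blow-up formula. Comparison
with (\ref{thzero}) now gives
\[p^\ell D_{X_1}(z)=p^\ell\vartheta^{n+r}\bigl(p^\rho\Theta_0(z)\bigr)G_{K_0}
\qquad\text{for $z\in\ba(\cl)$,}\]
where $p^\rho\Theta_0(z)\in\La$. The right hand side vanishes when $\Theta_0(z)=0$.\qed

\section{Almost rational plumbings}\label{plumb}

By a {\em graph} we mean a forest $\Ga$ with integer weights such that the associated
plumbing of spheres $X(\Ga)$ is negative definite. Let $|\Ga|$ be the order of
$H_1(\partial X(\Ga))$. The graph is {\em rational} if each component is a resolution graph
of a rational surface singularity. It is {\em almost rational} if it is rational or becomes
so when the weight of one vertex is lowered sufficiently. Every Seifert fibred homology
sphere, with one of its orientations, bounds an almost rational plumbing \cite{Ne}.

Given a bundle over $X(\Ga)$, write $F(\Ga)=F(\partial X(\Ga))$. The spheres $s_v$ of the
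plumbing define a module $\bh(\Ga)$ and a map
\[T:\bh(\Ga)\otimes_\La V\to F(\Ga).\]
Up to isomorphism $\bh(\Ga)$ is independent of the bundle: to remove the signs from the
relations, choose a vector $K_*$ in each orbit of $2H_2(X(\Ga);\z)$ and multiply $[K]$ by
$(-1)^{w((K-K_*)/2)}$. Disjoint union of graphs corresponds to tensor product. By its
definition, the module $\bh^+(\Ga)$ of \cite{OS2}, \cite{Ne}, taken with complex
coefficients, is the dual $\mathrm{Hom}_\La(\bh(\Ga),\co((p))/\La)$, with $U=p$. We can
therefore quote the following from \cite[Sections 6 and 8]{Ne}.

\begin{description}
\item[(a)]Rationality is preserved by deleting vertices and by lowering weights. Call $\Ga$
{\em dominant} if at each vertex the weight is less than minus the valency. Dominant graphs
are rational, and so is $E_8$.
\item[(b)]If $\Ga$ is rational then $\bh(\Ga)$ is free of rank $|\Ga|$.
\item[(c)]Let $\Ga$ be an almost rational tree whose boundary $Y$ is a homology sphere, and
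let $\cl$ be its lattice. Then $\bh(\Ga)\cong\La\oplus\bh_\tors$, where $\bh_\tors$ is the
torsion submodule. The Heegaard Floer group $HF^+(\overline Y)$ lies in even degrees, its
reduced part has rank $\dim\bh_\tors$, and $d(Y)=2\rho(\cl)$.
\end{description}

Together with the formula $\lambda=\chi(HF^+_{\mathrm{red}})-d/2$ of
\cite[Theorem~1.3]{OS1}, applied to $\overline Y$, statement (c) gives
\begin{equation}\label{lattcas}
-\lambda(Y)=\rho(\cl)+\dim\bh_\tors.
\end{equation}

From now on we assume that $\hf(Z)$ is supported in degrees of one parity, which we call
even. We grade $\hf(Z\#\partial X(\Ga))$ mod~$2$ so that the maps $D_{X(\Ga)}(z)$ have even
degree.

\begin{prop}\label{lattice}
If $\Ga$ is almost rational then for every bundle over $X(\Ga)$ the map $T$ is an
isomorphism of $\bh(\Ga)\otimes_\La V$ onto $F^\ev(\Ga)$.
\end{prop}

Let $v$ be a vertex of a graph $\Ga$. Let $\Ga^-$ be obtained by deleting $v$, and $\Ga^+$
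by raising the weight of $v$ by one, and suppose $\Ga^+$ is still negative definite. The
inclusions
\[X(\Ga^-)\subset X(\Ga)\subset X(\Ga^+)\#\cpb\]
are given by two consecutive cobordisms of an exact triangle, and $s_v=s_v^++e$, where
$s_v^+$ is the sphere of $v$ in $X(\Ga^+)$. Any bundle over $X(\Ga)$, and likewise any
bundle over $X(\Ga^+)$, comes from a bundle over $X(\Ga^+)\#\cpb$ with $w(e)$ odd. For such
a bundle we get an exact triangle
\[F(\Ga^-)\xrightarrow{f_1}F(\Ga)\xrightarrow{f_2}F(\Ga^+)\xrightarrow{f_3}F(\Ga^-).\]
By additivity of the index $f_1$ and $f_2$ have even degree, so $f_3$ has odd degree.
Expanding a determinant gives $|\Ga|=|\Ga^-|+|\Ga^+|$.

\begin{lemma}\label{maps}
There are $\La$-linear maps
\[\bh(\Ga^-)\xrightarrow{\phi_1}\bh(\Ga)\xrightarrow{\phi_2}\bh(\Ga^+)\]
such that $T\phi_j=f_jT$ for $j=1,2$, $\phi_2\phi_1=0$, and $\phi_2$ is onto.
\end{lemma}

\proof We specify characteristic vectors by their values on the spheres. Let $\phi_1[K]$ be
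the sum of the $[K']$ over all extensions $K'$ of $K$ to $\Ga$. Set
\[\phi_2[K]=\sum_{k\ \mathrm{odd}}c_k[K_k],\qquad
c_k=\vartheta^{-1}(-1)^{(k-1)/2}p^{(k^2-1)/8},\]
where $K_k$ has the value $\la K,s_v\ra-k$ on $s_v^+$ and agrees with $K$ on the other
spheres. The sums converge by (\ref{descent}).

Both maps respect the relations coming from vertices other than $v$, term by term. For the
vertex $v$, suppose $\nu=\nu(K,s_v)\ge0$. We have
\[(K+2s_v)_{k+2}=K_k+2s_v^+,\qquad\nu(K_k,s_v^+)=\nu-\frac{k+1}2,\qquad
c_{k+2}=-p^{(k+1)/2}c_k.\]
The relation between $[K_k]$ and $[K_k+2s_v^+]$, whichever of the two vectors is shorter,
therefore gives
\[c_{k+2}[K_k+2s_v^+]=-(-1)^{w(s_v^+)}p^\nu c_k[K_k]=(-1)^{w(s_v)}p^\nu c_k[K_k].\]
Summing over $k$ shows that $\phi_2$ respects the relation for $s_v$. The relation for
$-s_v$ is treated in the same way, with $k-2$ in place of $k+2$.

The identities $T\phi_j=f_jT$ follow by comparing coefficients of exponentials in the
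composition law, using (\ref{blow}) when $j=2$. Next, $\phi_2\phi_1[K]$ is $\sum_kc_k$
times the sum of all extensions of $K$ to $\Ga^+$, and this is zero because $c_{-k}=-c_k$.

Finally, $\phi_2[K]\equiv\frac12([K_1]-[K_{-1}])$ modulo $p$. So in
$\bh(\Ga^+)/(\im\,\phi_2+p\bh(\Ga^+))$ the class of a generator is unchanged when its value
on $s_v^+$ is increased by $2$. For large values the class is zero by (\ref{descent}). The
quotient therefore vanishes, and $\phi_2$ is onto by Nakayama's lemma.\qed

{\em Proof of Proposition~\ref{lattice}.} Call $\Ga$ {\em good} if, for every bundle, $T$ is
an isomorphism onto $F^\ev(\Ga)$ and $\chi(F(\Ga))=|\Ga|\dim V$. If $\Ga$ is good and
rational then $F^\od(\Ga)=0$, by (b). We proceed in three steps.

{\bf(I)} Dominant graphs are good. By (a) and (b) it is enough to prove that, for every
bundle,
\begin{equation}\label{claim}
\text{$T$ maps onto $F(\Ga)$, and }\dim F(\Ga)=|\Ga|\dim V.
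\end{equation}
We use induction on the number of vertices, the empty graph being clear. Choose a vertex
$v$ of valency at most one, and let $\Ga_m$ be the result of giving $v$ the weight
$m\le-1$. The graph $\Ga^-$ is dominant, and $\Ga_{-1}$ blows down to a dominant graph with
fewer vertices. Blowing up changes neither $|\Ga|$ nor the image of $T$. So (\ref{claim})
holds for $\Ga^-$ and $\Ga_{-1}$.

Suppose it holds for $\Ga_{m+1}=(\Ga_m)^+$. Then $F(\Ga^-)$ and $F(\Ga_{m+1})$ are both
even, so $f_3=0$, and $F(\Ga_m)$ has the required dimension. Given $\xi\in F(\Ga_m)$ we can
write $f_2\xi=T\phi_2\eta=f_2T\eta$ for some $\eta$. Then $\xi-T\eta=f_1T\zeta=T\phi_1\zeta$
for some $\zeta$, so $\xi\in\im\,T$. Thus (\ref{claim}) holds for every $\Ga_m$, and in
particular for $\Ga$.

{\bf(II)} If $\Ga$ is good, and $\Ga^-$ is good and rational, then $\Ga^+$ is good. The
Euler characteristic is given by the exact triangle. Since $F^\od(\Ga^-)=0$, the map $f_2$
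takes $F^\ev(\Ga)$ onto $F^\ev(\Ga^+)$, so the latter is the image of $T$. Now suppose
$T\xi=0$ for some $\xi\in\bh(\Ga^+)\otimes V$, and write $\xi=\phi_2\eta$. Then
$f_2T\eta=0$, so $T\eta=f_1T\zeta=T\phi_1\zeta$ for some $\zeta$. As $\Ga$ is good we get
$\eta=\phi_1\zeta$, and $\xi=\phi_2\phi_1\zeta=0$.

{\bf(III)} A rational graph is reached from a dominant one by raising weights one step at a
time, and all the intermediate graphs are rational. By (I), (II) and induction on the number
of vertices, rational graphs are good. An almost rational graph is reached from a rational
one by raising the weight of a single vertex, whose complement is rational. So it is good by
(II).\qed

{\em Proof of Theorem~\ref{ar}.} Let $X=X(\Ga)$ be the plumbing, with the trivial bundle.
Choose $n$ with $p^n\bh_\tors=0$, and let $Z$ be as in Lemma~\ref{test}, so that
$p^nV\neq0$. By Proposition~\ref{lattice} the finite-dimensional space $F^\ev(Y)$ is spanned
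by classes $D_X(z)y$ with $y\in V$ and $z\in\sym(\cl\otimes\co)$. Choose $k\ge1$ so large
that the $z$ of degree at most $4k-4$ suffice.

The manifold $X^{(k)}$ is the plumbing on the almost rational graph $\Ga'=\Ga\sqcup kE_8$.
The module $\bh(E_8)$ is free of rank one by (b), and for suitable signs
$[K]\mapsto\pm p^{|K|^2/8}$ maps it onto $\La$, hence isomorphically. So $\sum_K[K]$ is a
generator. It follows that the map $\bh(\Ga)\to\bh(\Ga')$ which sends $[K]$ to the sum of
its extensions is an isomorphism. Under $T$ it corresponds to the cobordism map
$F(Y)\to F(Y^{(k)})$, just as for $\phi_1$. By Proposition~\ref{lattice},
\begin{equation}\label{first}
F^\ev(Y^{(k)})\cong V\oplus(\bh_\tors\otimes_\La V),
\end{equation}
and this space is spanned by classes $D_{X^{(k)}}(z)y$ with $\deg z\le4k-4$.

By (\ref{glue}), then, $F^\ev(Y^{(k)})$ lies in the image of $\Pi$, and $\Pi$ has even
degree. The image of $\Pi$ is a graded subspace, hence invariant under $\iota$, so it
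contains the whole even part of $\hf(Z\#Y^{(k)})$. Proposition~\ref{sum}~(ii) now gives
\[\mathrm{Tor}_1^{\co[u]}\bigl(\hf(Z),\hfh{}^\od(Y^{(k)})\bigr)=0.\]
Both $8$ and $-8$ are eigenvalues of $u$ on $\hf(Z)$, and $u$ has no other eigenvalues on
$\hfh(Y^{(k)})$. We conclude that $\hfh(Y^{(k)})$ lies in even degrees. Let $H$ be its
generalized $8$-eigenspace, so that $\chi(\hfh(Y^{(k)}))=2\dim H$. By
Proposition~\ref{sum}~(i),
\begin{equation}\label{second}
F^\ev(Y^{(k)})\cong V\oplus(H\otimes_\La V).
\end{equation}

Both (\ref{first}) and (\ref{second}) are isomorphisms of $\La$ modules. For a finitely
generated $\La$ module $A$ let $n_j(A)=\dim p^jA/p^{j+1}A$, the number of cyclic summands of
length greater than $j$. This is additive under direct sums and multiplicative under tensor
products. Since $n_j(V)\neq0$ for $j\le n$, we obtain $n_j(H)=n_j(\bh_\tors)$ for $j\le n$.
For $j=n$ both sides are zero, and so they are zero for all larger $j$. Hence
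$\dim H=\dim\bh_\tors$. By (\ref{casson}) and (\ref{lattcas}),
\[h(Y)+k=h(Y^{(k)})=-\lambda(Y)+k-\dim\bh_\tors=\rho(\cl)+k.\]
Together with (c) this gives $h(Y)=\rho(\cl)=d(Y)/2$. The last statement of the theorem
follows because $h$ and $d$ are homomorphisms.\qed

\begin{thebibliography}{99}

\bibitem{ABDS}A.~Alfieri, J.~A.~Baldwin, I.~Dai and S.~Sivek. Instanton Floer homology of
almost-rational plumbings. {\em Geom. Topol.} 26, 2022.

\bibitem{BS}J.~A.~Baldwin and S.~Sivek. Instantons and L-space surgeries.
{\em J. Eur. Math. Soc.} 25, 2023.

\bibitem{BN}M.~Borodzik and A.~N\'emethi. Heegaard-Floer homologies of $(+1)$ surgeries on
torus knots. {\em Acta Math. Hungar.} 139, 2013.

\bibitem{BD}P.~J.~Braam and S.~K.~Donaldson. Floer's work on instanton homology, knots and
surgery. In {\em The Floer Memorial Volume}. Birkh\"auser, 1995.

\bibitem{CS}J.~H.~Conway and N.~J.~A.~Sloane. {\em Sphere Packings, Lattices and Groups}.
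Springer, third edition, 1999.

\bibitem{Do}S.~K.~Donaldson. {\em Floer Homology Groups in Yang-Mills Theory}. Cambridge
University Press, 2002.

\bibitem{El}N.~D.~Elkies. A characterization of the $\z^n$ lattice.
{\em Math. Res. Lett.} 2, 1995.

\bibitem{FS1}R.~Fintushel and R.~J.~Stern. Instanton homology of Seifert fibred homology
three spheres. {\em Proc. London Math. Soc.} 61, 1990.

\bibitem{FS2}R.~Fintushel and R.~J.~Stern. Donaldson invariants of $4$-manifolds with simple
type. {\em J. Differential Geom.} 42, 1995.

\bibitem{FS3}R.~Fintushel and R.~J.~Stern. The blowup formula for Donaldson invariants.
{\em Ann. of Math.} 143, 1996.

\bibitem{Fr1}K.~A.~Fr\o yshov. Equivariant aspects of Yang-Mills Floer theory.
{\em Topology} 41, 2002.

\bibitem{Fr2}K.~A.~Fr\o yshov. An inequality for the $h$-invariant in instanton Floer theory.
{\em Topology} 43, 2004.

\bibitem{Fr3}K.~A.~Fr\o yshov. Monopole Floer homology for rational homology $3$-spheres.
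{\em Duke Math. J.} 155, 2010.

\bibitem{Fu}K.~Fukaya. Floer homology of connected sum of homology $3$-spheres.
{\em Topology} 35, 1996.

\bibitem{Go}L.~G\"ottsche. Modular forms and Donaldson invariants for $4$-manifolds with
$b_+=1$. {\em J. Amer. Math. Soc.} 9, 1996.

\bibitem{GZ}L.~G\"ottsche and D.~Zagier. Jacobi forms and the structure of Donaldson
invariants for $4$-manifolds with $b_+=1$. {\em Selecta Math.} 4, 1998.

\bibitem{Lim}Y.~Lim. Knot concordance, the point class in instanton homology and Donaldson
invariants. arXiv:2401.00571.

\bibitem{Ne}A.~N\'emethi. On the Ozsv\'ath-Szab\'o invariant of negative definite plumbed
$3$-manifolds. {\em Geom. Topol.} 9, 2005.

\bibitem{OS1}P.~Ozsv\'ath and Z.~Szab\'o. Absolutely graded Floer homologies and intersection
forms for four-manifolds with boundary. {\em Adv. Math.} 173, 2003.

\bibitem{OS2}P.~Ozsv\'ath and Z.~Szab\'o. On the Floer homology of plumbed three-manifolds.
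{\em Geom. Topol.} 7, 2003.

\bibitem{Sc1}C.~Scaduto. Instantons and odd Khovanov homology. {\em J. Topol.} 8, 2015;
arXiv:1401.2093.

\bibitem{Sc2}C.~Scaduto. On definite lattices bounded by a homology $3$-sphere and Yang-Mills
instanton Floer theory. arXiv:1805.07875.

\bibitem{WW}E.~T.~Whittaker and G.~N.~Watson. {\em A Course of Modern Analysis}. Cambridge
University Press, fourth edition, 1927.

\bibitem{Wi}W.~Wieczorek. The Donaldson invariant and embedded $2$-spheres.
{\em J. Reine Angew. Math.} 489, 1997.

\end{thebibliography}

\end{document}
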